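\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Measure complexity and prime number theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A criterion in terms of measure complexity is given for a sequence to be disjoint from the M\"obius function with a power saving, and for its sum over the primes to reduce to sums over progressions of small modulus. It covers every product of boundedly many sequences whose complexity grows with exponent at most $1/20$ across all scales. The exponent does not depend on the number of factors.

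The criterion is verified for
(1) all primitive substitutions of Pisot type;
(2) rank-one subshifts with bounded parameters and no final spacers;
(3) polynomials of bounded degree in the digits, and read-once branching programs of small polynomial width.
Prime number theorems follow for (1) and for the totally ergodic systems in (2). In particular, every orbit of Chacon's system is equidistributed along the primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be the M\"obius function and $\Lambda$ the von Mangoldt function. By a topological dynamical system (t.d.s.) $(X,T)$ we mean a homeomorphism $T$ of a compact metric space $X$. Sarnak \cite{Sar} proposed the following.

\medskip
\noindent{\bf M\"obius Disjointness Conjecture.} {\em If $(X,T)$ has zero topological entropy, then $\sum_{n\le N}\mu(n)f(T^nx)=o(N)$ for all $f\in C(X)$ and $x\in X$.}
\medskip

Huang, Wang and Ye \cite{HWY}, building on an invariant of Ferenczi \cite{Fer}, proved the conjecture for systems whose invariant measures have sub-polynomial measure complexity. They remarked that the two-point Chowla conjecture, since proved in \cite{O1}, would allow sub-linear complexity. For logarithmic averages see \cite{FH,HXY}.

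The conjecture is modelled on questions about primes, but these results give no rate and say nothing about $(T^px)$ with $p$ prime. This cannot be avoided in general. The convergence can be arbitrarily slow \cite{AW}, and a uniquely ergodic continuous skew product on $\mathbb T^2$ can have orbits which are not equidistributed along the primes \cite{KLR}. Prime number theorems have been proved one family at a time. They are known for nilsystems \cite{GT}, analytic skew products \cite{KLR}, the Thue--Morse and Rudin--Shapiro sequences \cite{MR1,MR2}, primitive automatic sequences \cite{Mul}, the Zeckendorf sum of digits \cite{DMS}, and certain systems of Bourgain \cite{B1} related to rank one.

Our main result derives both a power saving and information on primes from a bound on complexity. Write $[N]=\{1,\dots,N\}$, and call a function \emph{$1$-bounded} if its modulus is at most $1$. For a $1$-bounded $g:\Z\to\mathbb C$ supported in $[N]$, put
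$$d_g(a,b)=\frac1N\sum_{n\in\Z}|g(n+a)-g(n+b)|\qquad(a,b\in\Z).$$
For $\epsilon>0$ and $0\le L\le L'$, let $S(g,\epsilon;L,L')$ be the least $m$ for which there are integers $h_1,\dots,h_m$ with the following property: every integer $|h|\le L'$ satisfies $d_g(h,h_i+u)\le\epsilon$ for some $i$ and some integer $|u|\le L$.

For $g(n)=f(T^nx)$, the number $S(g,\epsilon;0,N)$ counts the balls in a mean metric of length $N$ needed to cover a piece of the orbit. It is thus a finite form of the measure complexity of \cite{HWY}. In general, $S(g,\epsilon;L,L')$ is the complexity gained between the scales $L$ and $L'$. We say that $g$ is \emph{$(\epsilon,K)$-simple on $[N]$} if
$$S(g,\epsilon;L,L')\le K(L'/L)^{1/20}\qquad\text{for all }1\le L\le L'\le N.$$
Finally, let $\Lambda^\sharp_R(n)=-\sum_{d\mid n,\ d\le R}\mu(d)\log d$.

\begin{thm}\label{main}
Let $r\in\mathbb N$ and $0<\rho\le1/10$. There is $c=c(r,\rho)>0$ with the following property. Let $0<\kappa\le c$, let $g_1,\dots,g_r$ be $(N^{-\kappa},N^c)$-simple on $[N]$, and put $\xi=g_1\cdots g_r$ and $R=N^\rho$. Then
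\begin{equation}\label{eq-main}
\Big|\sum_{n\le N}\mu(n)\xi(n)\Big|+\Big|\sum_{n\le N}\big(\Lambda(n)-\Lambda_R^\sharp(n)\big)\xi(n)\Big|\ll_{r,\rho,\kappa}N^{1-\kappa/3}.
\end{equation}
\end{thm}

The point is that $r$ is arbitrary while $1/20$ stays fixed. Each factor has many almost periods, but the product need not have any, and expanding the factors in Fourier series costs a power of $N$ which grows with $r$. The sum of $\Lambda_R^\sharp\xi$ involves only sums of $\xi$ over multiples of the integers $d\le N^\rho$.

We apply Theorem \ref{main} to two classes of examples.

\subsection{Substitutions and rank-one systems}

A \emph{scale sequence} $(H_k)_{k\ge0}$, with its ring $\cO$, is of one of two kinds. In the first, $H_k=\lambda^k$ and $\cO=\Z[\lambda]$, where $\lambda$ is a Pisot number (integers $\lambda\ge2$ are allowed). In the second, $H_k=p_0\cdots p_{k-1}$ and $\cO=\Z$, where the $p_j\ge2$ are bounded integers.

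\begin{de}\label{def-pisot}
Let $\mathcal A$ be a finite set. Take nonempty words $w_0(a)$, $a\in\mathcal A$, over a finite alphabet, and substitutions $\sigma_0,\sigma_1,\dots$ of $\mathcal A$. If $\sigma_k(a)=b_1\cdots b_l$, put $w_{k+1}(a)=w_k(b_1)\cdots w_k(b_l)$. Suppose that for some scale sequence, some positive $v(a)\in\cO$ and some $\gamma,A>0$,
$$H_{k+1}v(a)=H_k\big(v(b_1)+\dots+v(b_l)\big),\qquad |w_k(a)|=\gamma H_kv(a)+O\big((k+1)^A\big).$$
Let $X$ be the set of two-sided sequences each of whose finite subwords occurs in some $w_k(a)$, and let $T$ be the shift. We call $(X,T)$ a \emph{Pisot system}.
\end{de}

There are two main examples.

(1) Say that a primitive substitution $\sigma$ is \emph{of Pisot type} if $|\sigma^k(a)|=\gamma_a\lambda^k+O(k^A)$ for a Pisot number $\lambda$ and some $\gamma_a>0$. It generates a Pisot system, because $(\gamma_a)$ is a Perron eigenvector and hence proportional to a vector over $\Z[\lambda]$. This class contains all primitive substitutions of constant length. It also contains those whose leading eigenvalue is a Pisot number and whose other eigenvalues have modulus at most $1$. We do not assume discrete spectrum.

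(2) Consider a rank-one subshift given by $B_0=0$ and $B_{k+1}=B_k1^{s_{k,1}}B_k\cdots1^{s_{k,p_k-1}}B_k$, with $p_k\ge2$ and $s_{k,j}\ge0$ bounded. It is a Pisot system with $w_k(s)=B_k1^s$ and $v=1$, since $|B_k|=\gamma p_0\cdots p_{k-1}+O(1)$. Chacon's system is the case $B_{k+1}=B_kB_k1B_k$.

Let $c_q(n)=\sum_{a\bmod q,\ (a,q)=1}e(an/q)$ be the Ramanujan sum, where $e(t)=e^{2\pi it}$.

\begin{thm}\label{thm-pisot}
Let $(X,T)$ be a Pisot system and let $f:X\to\mathbb C$ be locally constant. There is $c>0$ such that, uniformly in $x\in X$ and $Q\ge1$,
\begin{gather*}
\sum_{n\le N}\mu(n)f(T^nx)\ll N^{1-c},\\
\sum_{n\le N}\Lambda(n)f(T^nx)=\sum_{q\le \min(Q,N^{1/10})}g_N(q)\sum_{n\le N}c_q(n)f(T^nx)+O\big(NQ^{-1/3}+N^{1-c}\big).
\end{gather*}
The coefficients $g_N(q)$ do not depend on the system, and $g_N(q)\to\mu(q)/\varphi(q)$ as $N\to\infty$.
\end{thm}

\begin{cor}\label{cor-pnt}
Let $(X,T)$ be a Pisot system and $f\in C(X)$.
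\begin{enumerate}
\item If $(X,T)$ has a unique invariant probability measure $m$ and $m$ is totally ergodic, then uniformly in $x\in X$,
$$\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\int f\,dm .$$
\item If $(X,T)$ is generated by a primitive substitution of Pisot type, then the limit on the left exists for every $x\in X$.
\end{enumerate}
\end{cor}

Chacon's system is uniquely ergodic and weakly mixing, so part (1) applies to it. Part (2) extends the prime number theorems of \cite{MR1,Mul,DMS} for the Thue--Morse, primitive automatic and Zeckendorf sequences to all substitutions of Pisot type.

\subsection{Functions of the digits}

Write each $n\le N$ in base $q$, padded with zeros to the length of $N$. A \emph{read-once program of width $W$} is an automaton with $W$ states which reads these digits in increasing or in decreasing order. Its transitions may depend arbitrarily on the position, and its output is a $1$-bounded function of the final state.

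\begin{thm}\label{thm-digits}
Let $q\ge2$, $d\ge1$ and $0<\rho\le1/10$. There is $c>0$ such that the left side of \eqref{eq-main}, with $R=N^\rho$, is $O_{q,d,\rho}(N^{1-c})$ in each of the following cases.
\begin{enumerate}
\item $\xi(n)=e(P(n_0,n_1,\dots))$, where $n_0,n_1,\dots$ are the digits of $n$ and $P$ is any real polynomial of degree at most $d$.
\item $\xi(n)$ is the output of a read-once program of width at most $N^c$.
\end{enumerate}
\end{thm}

Part (1) gives the bounded degree case of the conjecture on low-degree polynomials in \cite[Conjecture 1.7]{KKV}. Degree one over $\mathbb F_2$ was treated by Bourgain \cite{B2}. The proofs of Theorems \ref{thm-pisot} and \ref{thm-digits} only verify the hypothesis of Theorem \ref{main}, and that hypothesis is preserved by products. So \eqref{eq-main} also holds with a power saving for products of boundedly many of these sequences, in unrelated bases and with unrelated Pisot numbers.

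\subsection{The method}

In a bilinear sum $\sum\alpha(m)\beta(n)\xi(mn)$ we fix $n$ and remove the factors of $\xi$ one at a time, by differencing $m$ along their almost periods. This is modelled on the removal of digits in \cite{Spi}. What remains is a box norm of $\alpha$ along sparse sets which depend on $n$. The complexity hypothesis makes these sets transverse for different $n$. A concatenation argument, of the kind developed in \cite{TZ,PP,KKL}, then bounds the average over $n$ by a Gowers norm of $\alpha$.

We therefore need a power saving for the Gowers norms of $\mu$. The bounds obtained through the inverse theorem, such as Leng's \cite{Len}, are weaker than this, so a proof is included in Section \ref{sec-gowers}. It uses degree lowering, as in \cite{PP}, together with small primes, in the spirit of \cite{Kat,BSZ}.

The one deep input is the theorem of \cite{O2}, at present a preprint, that no Dirichlet $L$-function vanishes in $\Re s>7/8$. Any fixed zero-free half-plane would suffice. Baker and Harman \cite{BH} showed that if no Dirichlet $L$-function vanishes in $\Re s>a$, where $3/5\le a<1$, then $\sup_\theta|\sum_{n\le N}\mu(n)e(n\theta)|\le N^{(1+a)/2+o(1)}$. Hence
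\begin{equation}\label{eq-dav}
\sup_\theta\Big|\sum_{n\le N}\mu(n)e(n\theta)\Big|\le N^{15/16+o(1)}.
\end{equation}

Our examples rely on return times which lie close to a lattice or to a cut-and-project set. The method leaves the following open.

\begin{ques}
Do the conclusions of Theorem \ref{thm-pisot} hold for every primitive substitution, or for every linearly recurrent subshift?
\end{ques}

\section{Some basic properties of simple sequences}\label{sec-simple}

In this section we turn the bound on complexity into a supply of almost periods. Throughout the paper $N$ is large, $\delta=1/20$ and $N_0=N^{1/10}$. For real $M$ we write $[M]=\Z\cap[1,M]$, and $\|t\|$ is the distance from $t$ to $\Z$. The letters $c$ and $C$ denote positive constants which may change from line to line. Measures on $\Z$ are finitely supported, and $\widehat f(\theta)=\sum_nf(n)e(-n\theta)$.

We use two standard estimates (see \cite[Chapters 7 and 9]{IK}). The first is the large sieve: if $f$ is supported in an interval of length $M$ and the points $\theta_l\in\R/\Z$ are $\Delta$-separated, then $\sum_l|\widehat f(\theta_l)|^2\ll(M+\Delta^{-1})\sum|f|^2$. The second is the mean value theorem: if the support of $f$ is $L$-separated, then the integral of $|\widehat f|^2$ over an arc of length $2/L$ is $\ll L^{-1}\sum|f|^2$.

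Put
$$\fM(Q)=\{\theta\in\R/\Z:\ \|q\theta\|\le Q/N\text{ for some }1\le q\le Q\}.$$

\begin{lem}\label{lem-periods}
Let $0<\kappa\le1$ be fixed, $\epsilon=N^{-\kappa}$, and let $g$ be $(\epsilon,K)$-simple on $[N]$. Put $K_1=K/\epsilon$. There are a $1$-bounded function $\tilde g$ supported in $[-N,2N]$ and a symmetric probability measure $\nu$ on $[-N,N]$ with $\widehat\nu\ge0$ such that:
\begin{enumerate}
\item $\sum_n|g(n)-\tilde g(n)|\ll\epsilon^{1/2}N$;
\item $|\tilde g(n+h)-\tilde g(n)|\ll\epsilon^{1/2}\log^2N$ for all $n\in\Z$ and $h\in\operatorname{supp}\nu$;
\item $N\int_0^1\widehat\nu\ll K_1N^\delta$, and $N\int_{\fM(Q)}\widehat\nu\ll K_1^2Q^{3\delta}$ for every power of two $Q\le N_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The pseudometric $d_g$ is translation invariant. Let
$$B=\{h\in\Z:\ |h|\le2\epsilon N,\ d_g(h,0)\le2\epsilon\}.$$

\medskip\noindent{\bf Step 1: Smoothing.}
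Let $t_0=\lceil\epsilon^{-1/2}\rceil$, and write $tB$ for the $t$-fold sumset. These sets increase with $t$, and $|(t_0+1)B|\ll N$. So for some $0\le t\le t_0$,
$$|(t+1)B|\le\big(1+O(\epsilon^{1/2}\log N)\big)|tB|.$$
Put $\tilde g(n)=\E_{a\in tB}\,g(n+a)$. Since $d_g(a,0)\le2t\epsilon$ on $tB$, we get (1). If $h\in B$, then $tB$ and $tB+h$ both lie in $(t+1)B$. Hence
\begin{equation}\label{eq-smooth}
|\tilde g(n+h)-\tilde g(n)|\ll\epsilon^{1/2}\log N\qquad(n\in\Z,\ h\in B).
\end{equation}

\medskip\noindent{\bf Step 2: Sets with differences in $B$.}
For $1\le L\le N$, the integers in $[0,\epsilon L]$ are covered by $3KL^\delta$ balls of $d_g$-radius $\epsilon$. So there is a set $A(L)\subseteq[0,L]$ with
$$A(L)-A(L)\subseteq B,\qquad |A(L)|\gg L^{1-\delta}/K_1.$$

Next let $1\le Q\le N_0$, and consider the points $x_j=\lfloor4jN/Q\rfloor$ for $0\le j\le\epsilon Q/4$. By the bound for $S(g,\epsilon;N/Q,N)$, there are integers $|u_j|\le N/Q$ such that the points $x_j-u_j$ are covered by $KQ^\delta$ balls of radius $\epsilon$. These points are $(N/Q)$-separated, and their mutual distances are at most $2\epsilon N$. So there is an $(N/Q)$-separated set $A'(Q)$ with
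$$A'(Q)-A'(Q)\subseteq B,\qquad |A'(Q)|\gg Q^{1-\delta}/K_1.$$

\medskip\noindent{\bf Step 3: The measure.}
Let $\sigma_A$ be the uniform measure on a set $A$. Define $\nu$ by $\widehat\nu=\prod_A|\widehat\sigma_A|^2$, where $A$ runs over $A(N)$ and over the sets $A(Q^2)$ and $A'(Q)$ for the powers of two $Q\le N_0$. Each point of $\operatorname{supp}\nu$ is a sum of $O(\log N)$ elements of $B$. So $\nu$ is supported in $[-N,N]$, and (2) follows from \eqref{eq-smooth}. By Parseval's identity $\int\widehat\nu\le1/|A(N)|$, which is the first bound in (3).

The set $\fM(Q)$ is covered by the arcs $|\theta-a/q|\le Q/N$ with $q\le Q$ and $(a,q)=1$. These arcs are $Q^{-2}/2$-separated. By the mean value theorem, the integral of $|\widehat\sigma_{A'(Q)}|^2$ over each arc is $\ll Q/(N|A'(Q)|)\ll K_1Q^\delta/N$. By the large sieve, the maxima of $|\widehat\sigma_{A(Q^2)}|^2$ on the arcs have sum $\ll Q^2/|A(Q^2)|\ll K_1Q^{2\delta}$. Multiplying these bounds finishes the proof.
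\end{proof}

For $n\ge1$ we define a probability measure by $\nu^{(n)}(h)=\nu(nh)/\sum_{h'}\nu(nh')$. Its support consists of almost periods of $m\mapsto\tilde g(nm)$. We have $\sum_{h}\nu(nh)=\frac1n\sum_{a\bmod n}\widehat\nu(a/n)\ge\frac1n$, so
\begin{equation}\label{eq-section}
\nu^{(n)}(h)\le n\,\nu(nh)\le n\int_0^1\widehat\nu\ll nK_1N^{\delta-1}.
\end{equation}
The restriction of a positive definite function to a subgroup is positive definite, so $0\le\widehat{\nu^{(n)}}\le1$. The next lemma is the transversality mentioned in the introduction.

\begin{lem}\label{lem-trans}
Let $N_0\le V\le2N/N_0$ and $M=2N/V$. Then
$$\E_{V<n,n'\le2V}\ M\int_0^1\widehat{\nu^{(n)}}\,\widehat{\nu^{(n')}}\ll K_1^4.$$
\end{lem}

\begin{proof}
Let $F(n)=l^{-1}(1-|n|/l)_+$ with $l=\lceil4V\rceil$. Then $F\gg1/V$ on $(V,2V]$, and $0\le\widehat F(t)\ll\min(1,(V\|t\|)^{-2})$. By Parseval's identity and \eqref{eq-section}, the left side is
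$$\ll MV^2\sum_{|h|\le M}\Big(\sum_nF(n)\nu(nh)\Big)^2=MV^2\sum_{|h|\le M}\Big(\int_0^1\widehat\nu(\theta)\widehat F(h\theta)\,d\theta\Big)^2.$$
By Minkowski's inequality this is
$$\ll\Big(N\int_0^1\widehat\nu(\theta)\,p(\theta)^{1/2}d\theta\Big)^2,\qquad\text{where } p(\theta)=\frac1M\sum_{|h|\le M}\widehat F(h\theta)^2.$$

Let $Q\le N_0$ and $\theta\notin\fM(Q)$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le N/Q$ and $|q\theta-a|\le Q/N$, and necessarily $q>Q$. On a block of at most $q/2$ consecutive $h$, the points $h\theta$ are $1/(2q)$-separated. Therefore
$$p(\theta)\ll\frac1M\Big(\frac Mq+1\Big)\Big(1+\frac qV\Big)\ll\frac1q+\frac1V+\frac1M+\frac qN\ll\frac1Q.$$
Summing over the powers of two $Q\le N_0$ and using Lemma \ref{lem-periods}(3), we get
$$N\int_0^1\widehat\nu\,p^{1/2}\ll\sum_QK_1^2Q^{3\delta-1/2}+K_1N^\delta N_0^{-1/2}\ll K_1^2.\qedhere$$
\end{proof}

\section{Some estimates for box norms}

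Let $\cC$ denote complex conjugation. Put $\Delta_hf(x)=f(x)\overline{f(x+h)}$ and $\Delta_{(h_1,\dots,h_s)}=\Delta_{h_1}\cdots\Delta_{h_s}$. For $f$ supported in $[M]$, the Gowers norm is given by
$$\|f\|_{U^s[M]}^{2^s}=M^{-s-1}\sum_{h\in\Z^s}\sum_x\Delta_hf(x).$$
We use the triangle inequality and the Gowers--Cauchy--Schwarz inequality for these norms, and their invariance under multiplication by $e(\theta x)$ when $s\ge2$.

For probability measures $\nu_1,\dots,\nu_s$ on $\Z$, put
$$[f]_{\nu_1,\dots,\nu_s}=\E\sum_x\Delta_{(y_1'-y_1,\dots,y_s'-y_s)}f(x)\ \ge0,$$
where all the $y_j,y_j'$ are independent and $y_j,y_j'$ have law $\nu_j$.

Let $z,y_1,\dots,y_s$ be independent random variables, and let $b_j(z,y)$ be $1$-bounded and independent of $y_j$. Then $s$ applications of the Cauchy--Schwarz inequality give, for any function $\Phi$,
\begin{equation}\label{eq-cs}
\Big|\E\,\Phi(z,y)\prod_{j=1}^sb_j(z,y)\Big|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}\Phi(z,y_1^{\omega_1},\dots,y_s^{\omega_s}),
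\end{equation}
where $y_j^0,y_j^1$ are independent copies of $y_j$. Conditionally on $z$ the right side is nonnegative. So an integer coordinate of $z$ which ranges over an interval may afterwards be summed over all of $\Z$.

\begin{lem}\label{lem-remove}
Let $f$ be supported in $[M]$, and let $\nu_1,\dots,\nu_r$ be probability measures on $[-M,M]$. Let $b_1,\dots,b_r$ be $1$-bounded, with $|b_j(x+h)-b_j(x)|\le\epsilon'$ for all $x\in\Z$ and $h\in\operatorname{supp}\nu_j$. Then
$$\Big|\sum_xf(x)\prod_{j=1}^rb_j(x)\Big|\ll_rM\big([f]_{\nu_1,\dots,\nu_r}/M\big)^{1/2^r}+\epsilon'\sum_x|f(x)|.$$
\end{lem}

\begin{proof}
Replace $x$ by $x+y_1+\dots+y_r$, with $y_j$ of law $\nu_j$. Delete $y_j$ from the argument of $b_j$ for each $j$, at a total cost of $r\epsilon'\sum|f|$. Now $x$ ranges over $O(M)$ integers, and \eqref{eq-cs} applies.
\end{proof}

The next lemma will allow us to insert a small prime factor into a variable.

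\begin{lem}\label{lem-primes}
Let $B\ge2$ with $B^{2^{s+1}+1}\le M$. Let $\cP$ be the set of primes in $(B,2B]$, let $I\subseteq[M]$ be an interval, and put
$$w(n)=1_I(n)\big(\E_{p\in\cP}\,p1_{p\mid n}-1\big).$$
If $\nu_1,\dots,\nu_s$ are probability measures on $[-M,M]$ with all atoms at most $1/B$, then $[w]_{\nu_1,\dots,\nu_s}\ll_sM(\log M)^{O_s(1)}/B$. Also $\sum|w|\ll M$.
\end{lem}

\begin{proof}
The last claim is clear. Fix $h\in\Z^s$ and expand $\sum_x\Delta_hw(x)$. It is an average, over $(p_\omega)\in\cP^{\{0,1\}^s}$, of the sum of
$$\prod_\omega\big(p_\omega1_{p_\omega\mid x+\omega\cdot h}-1\big)$$
over $x$ in an interval. Both the size and the period of this product are $O(B^{2^s})$. So we may replace it by its mean value, with an error $O(B^{2^{s+1}})=O(M/B)$.

The mean value factors over the distinct primes, and it vanishes if some prime occurs only once. Suppose $p$ occurs at exactly $j\ge2$ vertices $\omega$. Its factor is $O(B^{j-1})$, and it is $O(B^{j-2})$ unless the numbers $\omega\cdot h$ at these vertices are all congruent modulo $p$. We sum this factor over $p\in\cP$ with the weight $|\cP|^{-j}\ll(B/\log B)^{-j}$. The result is always $(\log M)^{O(1)}$. If the numbers $\omega\cdot h$ are distinct, then the congruences hold for only $O(\log M)$ primes, and the result is $O((\log M)^{O(1)}/B)$. By the hypothesis on atoms, the $\omega\cdot h$ fail to be distinct with probability $O(1/B)$.
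\end{proof}

The last lemma of this section is the concatenation step. Its proof follows the scheme of \cite{TZ,PP,KKL}.

\begin{lem}\label{lem-concat}
For each $r\ge1$ there are $s\ge2$ and $c,C>0$ with the following property. Let $\nu_{j,i}$, for $1\le j\le r$ and $i$ in a finite set, be probability measures on $[-M,M]$. Let $\Theta\ge1$, and suppose that
$$\E_{i,i'}\,M\int_0^1|\widehat\nu_{j,i}|^4|\widehat\nu_{j,i'}|^4\le\Theta\qquad(1\le j\le r).$$
Then every $1$-bounded $f$ supported in $[M]$ satisfies
$$\E_i\,[f]_{\nu_{1,i},\dots,\nu_{r,i}}\ll_rM\,\Theta^C\|f\|_{U^s[M]}^c.$$
\end{lem}

\begin{proof}
Write the left side as $AM$. We have $AM=\sum_xf(x)\,\E_iD_i(x)$, where
$$D_i(x)=\E\prod_{\omega\in\{0,1\}^r\setminus\{0\}}\cC^{|\omega|}f\big(x+\omega\cdot(y'-y)\big)$$
and $y_j,y_j'$ have law $\nu_{j,i}$. Hence $A^2\le M^{-1}\E_{i,i'}\sum_xD_i(x)\overline{D_{i'}(x)}$.

Call the variables of $D_{i'}$ by the names $z_j,z_j'$, and replace $x$ by $x+\sum_{j\le r}(y_j+z_j)$. A factor of $D_i$ with $\omega_j=1$ no longer depends on $y_j$. A factor of $\overline{D_{i'}}$ with $\omega_j=1$ no longer depends on $z_j$. We apply \eqref{eq-cs} in the $2r-2$ variables $y_j,z_j$ with $j<r$; for $r=1$ there is nothing to do. Only the two factors with $\omega=(0,\dots,0,1)$ remain. The part of their arguments involving the index $r$ is $y_r'+z_r$ for one and $y_r+z_r'$ for the other. By Parseval's identity,
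$$A^{2^{2r-1}}\ll\E_{i,i'}\E_{h,h'}\frac1M\int_0^1|\widehat{\Delta_h\Delta_{h'}f}|^2\,|\widehat\nu_{r,i}|^2|\widehat\nu_{r,i'}|^2.$$
Here $h$ is distributed as $(y_j'-y_j)_{j<r}$ and $h'$ as $(z_j'-z_j)_{j<r}$. Another application of Cauchy--Schwarz gives
\begin{equation}\label{eq-concat}
A^{2^{2r}}\ll\Theta\,\E_{i,i',h,h'}\|\Delta_h\Delta_{h'}f\|_{U^2[M]}^4
=\Theta\,M^{-3}\sum_{u\in\Z^2}\E_{i',h'}\E_i\,[\Delta_u\Delta_{h'}f]_{\nu_{1,i},\dots,\nu_{r-1,i}}.
\end{equation}
For $r=1$ the first inequality proves the lemma with $s=2$.

Let $r>1$, and let $s$ be the order already found for $r-1$. We apply the lemma for $r-1$ to the average over $i$, and then H\"older's inequality. The right side of \eqref{eq-concat} is at most $O(\Theta^C)$ times a positive power of
$$M^{-2}\sum_u\E_{i',h'}\|\Delta_u\Delta_{h'}f\|_{U^s[M]}^{2^s}
=M^{-s-3}\sum_{u'\in\Z^{s+2}}\E_{i'}\,[\Delta_{u'}f]_{\nu_{1,i'},\dots,\nu_{r-1,i'}}.$$
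We apply the lemma for $r-1$ again, now to the average over $i'$. This bounds the last expression by $O(\Theta^C)$ times a positive power of
$$M^{-s-2}\sum_{u'}\|\Delta_{u'}f\|_{U^s[M]}^{2^s}=\|f\|_{U^{2s+2}[M]}^{2^{2s+2}}.$$
So the lemma holds for $r$, with order $2s+2$.
\end{proof}

\section{Uniformity of the M\"obius function}\label{sec-gowers}

In this section we prove the following auxiliary estimate.

\begin{prop}\label{prop-gowers}
For each $k\ge2$ there is $c_k\in(0,1]$ such that $\|\mu1_I\|_{U^k[N]}\ll_kN^{-c_k}$ for all intervals $I\subseteq[N]$.
\end{prop}

Let $P$ be a prime and $G=\Z/P\Z$. A \emph{dual function of dimension $s$} is a function
$$\Psi(x)=\E_{u\in G^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_\omega(x+\omega\cdot u),$$
where the $f_\omega:G\to\mathbb C$ are $1$-bounded. We regard $\Psi$ also as a periodic function on $\Z$. If $P\nmid t$, then $x\mapsto\Psi(tx)$ is again a dual function. For $s\ge2$ and $\psi\in P^{-1}\Z$, so is $e(\psi x)\Psi(x)$, because $x=(x+u_1)+(x+u_2)-(x+u_1+u_2)$.

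Suppose that $f$ is $1$-bounded and supported in $[N]$, and that $4N\le P\le8N$. Then $\|f\|_{U^s(G)}\asymp\|f\|_{U^s[N]}$. With $f_\omega=\cC^{|\omega|}f$ we have
\begin{equation}\label{eq-dual}
\|f\|_{U^s[N]}^{2^s}\asymp\frac1N\sum_xf(x)\Psi(x).
\end{equation}

\begin{lem}\label{lem-dual}
Let $\Psi$ be a dual function of dimension $s$. Let $w$ be supported in $[M]$, let $\sigma$ be the uniform measure on $[M]$, and let $m,m'\in\Z$.
\begin{enumerate}
\item Both $\sum_nw(n)\Psi(mn)$ and $\sum_nw(n)\Psi(mn)\overline{\Psi(m'n)}$ are $O\big(M([w]_{\sigma,\dots,\sigma}/M)^{1/2^s}\big)$, with $s$ copies of $\sigma$. They are also $O(M\|w\|_{U^{s+1}[M]})$.
\item If $s\ge3$ and $\psi\in P^{-1}\Z$, then $|\E_{x\in G}\Psi(x)e(\psi x)|\le\|f_{(1,0,\dots,0)}\|_{U^{s-1}(G)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Replace $n$ by $n+\sum_iy_i$, with $y_i$ uniform in $[M]$. Replace $u_i$ by $u_i-my_i$ in $\Psi(mn)$, and by $u_i-m'y_i$ in $\Psi(m'n)$. A factor with $\omega_i=1$ does not depend on $y_i$, so \eqref{eq-cs} gives the first bound. The second follows from
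$$[w]_{\sigma,\dots,\sigma}\ll M^{-s}\sum_h\Big|\sum_x\Delta_hw(x)\Big|\ll M\|w\|_{U^{s+1}[M]}^{2^s},$$
where the last step is Cauchy--Schwarz.

(2) Replace $x$ by $x+y_2+\dots+y_s$ and $u_i$ by $u_i-y_i$ for $i\ge2$, with $y_i$ uniform in $G$. We apply \eqref{eq-cs} in $y_2,\dots,y_s$. Only $e(\psi x)f_{(1,0,\dots,0)}(x+u_1)$ remains, and the character cancels because $s-1\ge2$.
\end{proof}

The next lemma lowers the degree. It says that a function which correlates with many small dilates of one dual function is structured to a lower order.

\begin{lem}\label{lem-lower}
For each $k\ge2$ there is $C$ with the following property. If $\Psi$ is a dual function of dimension $k+1$, $\alpha$ is $1$-bounded and supported in $[M]$, and $B\ge2$, then
$$\eta:=\E_{B<b\le2B}\Big|\frac1M\sum_m\alpha(m)\Psi(bm)\Big|\ll_kB^{-1/C}+B^C\|\alpha\|_{U^k[M]}.$$
\end{lem}

\begin{proof}
We may assume that $B$ is large and $\eta\ge B^{-1/C}$, with $C$ large in terms of $k$. It suffices to prove that $\|\alpha\|_{U^k[M]}\gg B^{-O_k(1)}$. For $g:G\to\mathbb C$ and $\psi\in P^{-1}\Z/\Z$, write $g^\wedge(\psi)=\E_xg(x)e(-\psi x)$. For $a\in\Z^{k-1}$ put
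$$A_a(\theta)=\frac1M\sum_m\Delta_a\alpha(m)e(\theta m).$$

\medskip\noindent{\bf Step 1: Pass to frequencies.}
Fix $b$. Replace $m$ by $m+y_1+\dots+y_{k-1}$ and $u_i$ by $u_i-by_i$ for $i\le k-1$, with $y_i$ uniform in $[M]$. Then \eqref{eq-cs} removes every $f_\omega$ except the three with $\omega_1=\dots=\omega_{k-1}=0$. Call these $f_1,f_2,f_3$, and put $g_i=\Delta_{ba}f_i$. The $2^{k-1}$-th power of the $b$-th term of $\eta$ is therefore
$$\ll M^{1-k}\sum_{a\in(-M,M)^{k-1}}\Big|\frac1M\sum_m\Delta_a\alpha(m)\,\E_{u,v\in G}\,g_1(bm+u)g_2(bm+v)g_3(bm+u+v)\Big|.$$
The expression inside the absolute value equals $\sum_\psi g_1^\wedge(\psi)g_2^\wedge(\psi)g_3^\wedge(-\psi)A_a(b\psi)$. By Parseval's identity its modulus is at most $\max_\psi|g_1^\wedge(\psi)A_a(b\psi)|$.

Put $\eta_1=\eta^{2^{k-1}}$. It follows that there are $\gg\eta_1M^{k-1}$ vectors $a$, which we call good, with the following property. For $\gg\eta_1B$ values of $b$ there is $\psi(b)$ with
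$$|(\Delta_{ba}f_1)^\wedge(\psi(b))|\gg\eta_1,\qquad|A_a(b\psi(b))|\gg\eta_1.$$
Fix a good $a$. By the large sieve, a $1/M$-separated set on which $|A_a|\gg\eta_1$ has $O(\eta_1^{-2})$ elements. So there are a point $\theta_a$ and a set $\mathcal B$ of $\gg\eta_1^3B$ of these $b$ such that
\begin{equation}\label{eq-freq}
|A_a(\theta_a)|\gg\eta_1,\qquad\|b\psi(b)-\theta_a\|\le1/M\quad(b\in\mathcal B).
\end{equation}

\medskip\noindent{\bf Step 2: Find a linear relation among the $\psi(b)$.}
Let $J=2^{k-1}$. We can write $\Delta_{ba}f_1(x)=\prod_{j\le J}F_j(x+bl_j)$, where each $F_j$ is $f_1$ or $\overline{f_1}$, and the $l_j$ are the integers $\omega\cdot a$ with $\omega\in\{0,1\}^{k-1}$. For suitable $\gamma(b)$ of modulus one, the function $W(b,x)=1_{\mathcal B}(b)\gamma(b)e(-\psi(b)x)$ satisfies
$$\sum_b\E_{x\in G}W(b,x)\prod_{j\le J}F_j(x+bl_j)\gg\eta_1^4B.$$
Replace $b$ by $b+\sum_jy_j$ and $x$ by $x-\sum_jl_jy_j$, with $y_j$ uniform in $[B]$. The $j$-th factor does not depend on $y_j$, so \eqref{eq-cs} removes all the $F_j$. What remains is an average over $b$ and $t\in(-B,B)^J$ of the mean over $x$ of a product of $2^J$ values of $W$. This mean has modulus one if
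\begin{equation}\label{eq-cube}
b_\omega:=b+\omega\cdot t\in\mathcal B\ \text{ for all }\omega\in\{0,1\}^J,\qquad\sum_\omega(-1)^{|\omega|}\psi(b_\omega)=0\ \text{ in }\R/\Z,
\end{equation}
and it is zero otherwise. Hence \eqref{eq-cube} holds for $\gg\eta_1^{2^{J+2}}B^{J+1}$ pairs $(b,t)$. Only $O(B^J)$ pairs have some $t_j=0$. If $C$ is large enough, we can therefore choose a pair satisfying \eqref{eq-cube} with all $t_j\ne0$.

\medskip\noindent{\bf Step 3: Show that $\theta_a$ is close to a rational number.}
Multiply the relation in \eqref{eq-cube} by $\prod_\omega b_\omega$ and use \eqref{eq-freq}. We obtain
$$\|q\theta_a\|\ll B^{2^J}/M,\qquad\text{where }q=\Big(\prod_\omega b_\omega\Big)\sum_\omega\frac{(-1)^{|\omega|}}{b_\omega}.$$
The integer $q$ is $O(B^{2^J})$. It is nonzero, because
$$\sum_\omega\frac{(-1)^{|\omega|}}{b_\omega}=J!\,t_1\cdots t_J\int_{[0,1]^J}\frac{dv}{(b+v\cdot t)^{J+1}}$$
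and the integrand is positive. Thus the points $\theta_a$, for all good $a$, lie in a union of $B^{O(1)}$ arcs of length $c\eta_1/M$, where $c$ is a small constant.

The function $A_a$ has Lipschitz constant $O(M)$. By pigeonholing the arc, we find a single $\theta$ with $\sum_a|A_a(\theta)|^2\gg B^{-O(1)}M^{k-1}$. On the other hand,
$$\sum_a|A_a(\theta)|^2=M^{-2}\sum_{a,h,m}\Delta_h\Delta_a\alpha(m)\,e(\theta m)\overline{e(\theta(m+h))}\le M^{k-1}\|\alpha\|_{U^k[M]}^{2^k}$$
by the Gowers--Cauchy--Schwarz inequality. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gowers}]
For $k=2$ the result follows from \eqref{eq-dav} and Parseval's identity. Assume it for some $k\ge2$. Let $f=\mu1_I$, and let $\Psi$ be the dual function of dimension $k+1$ in \eqref{eq-dual}. We must save a power of $N$ in $\sum_{x\in I}\mu(x)\Psi(x)$.

Put $N_1=N^{c_k/4}$, $\mu_\le=\mu1_{[N_1]}$ and $\mu_>=\mu-\mu_\le$. We use Vaughan's identity
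\begin{equation}\label{eq-vaughan}
\mu=2\mu_\le-\mu_\le*\mu_\le*1+\mu_>*(\mu_>*1).
\end{equation}
The first term contributes $O(N_1)$. The indicator of an arithmetic progression in $G$ is a combination of characters whose coefficients have total modulus $O(\log P)$. So by Lemma \ref{lem-dual}(2) and the induction hypothesis, the second term contributes $\ll N_1^2N^{1-c_k}\log N$, which is acceptable.

In the third term, $\mu_>*1$ is supported on $n>N_1$ and is bounded by the divisor function. We restrict $n$ to a range $(V,2V]$ with $N_1\le V\le N/N_1$, and put $M=N/V$. We expand $1_I(mn)$ in characters of $G$ and absorb these into $\Psi$. It now suffices to show, for every dual function $\Psi$ of dimension $k+1$, that
$$\sum_{V<n\le2V}E(n)\ll VN^{-c},\qquad E(n)=\Big|\frac1M\sum_m\alpha(m)\Psi(mn)\Big|^2,\qquad\alpha=\mu1_{(N_1,M]}.$$

Let $B$ be a small fixed power of $N_1$, with $B^{2^{k+3}}\le N_1$ and $B^{C+1}\le N_1^{c_k}$, where $C$ is the constant of Lemma \ref{lem-lower}. Let $w$ be the function of Lemma \ref{lem-primes} for the interval $(V,2V]$. Expanding the square in $E(n)$ and applying Lemmas \ref{lem-dual}(1) and \ref{lem-primes}, we get $\sum_nw(n)E(n)\ll VN^{-c}$. Therefore
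\begin{align*}
\sum_{V<n\le2V}E(n)&=\E_{p\in\cP}\ p\sum_{V/p<t\le2V/p}E(pt)+O(VN^{-c})\\
&\ll V\log B\max_{1\le t\le2V/B}\E_{B<b\le2B}E(bt)+VN^{-c}.
\end{align*}
For each such $t$, the function $x\mapsto\Psi(tx)$ is a dual function. By the induction hypothesis, $\|\alpha\|_{U^k[M]}\ll N_1^{-c_k}$. So Lemma \ref{lem-lower} gives $\E_bE(bt)\ll B^{-1/C}+B^{-1}$, and the induction is complete.
\end{proof}

\begin{cor}\label{cor-conv}
Let $R\ge1$ and let $J\subseteq(R,\infty)$ be an interval. Let $F$ be $(\mu1_J)*\beta$ or $(\mu1_J\log)*\beta$, where $|\beta(n)|\le\tau(n)\log(3n)$ and $\tau$ is the divisor function. For each $s\ge2$ there is $c>0$ such that
$$\|F1_{[M]}\|_{U^s[M]}\le M^{o(1)}R^{-c}.$$
\end{cor}

\begin{proof}
We have $|F|\le M^{o(1)}$ on $[M]$. By \eqref{eq-dual} it suffices to show that $\sum_{x\le M}F(x)\Psi(x)$ is at most $M^{1+o(1)}R^{-c}$ in modulus, for dual functions $\Psi$ of dimension $s$. Write $x=mn$, where $n\le M/R$ is the argument of $\beta$. By partial summation, Lemma \ref{lem-dual}(1) and Proposition \ref{prop-gowers}, the sum over $m$ is $\ll(M/n)^{1-c}\log M$. Now sum over $n$.
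\end{proof}

\section{Proof of Theorem \ref{main}}

We first bound the two kinds of sums which arise from Vaughan's identity.

\begin{prop}\label{prop-types}
For each $r$ there are $s\ge2$ and $c,C>0$ with the following property. Let $\epsilon=N^{-\kappa}$ with $\kappa>0$ fixed, and suppose $K_1=K/\epsilon\le N_0$. Let $\xi$ be a product of $r$ functions which are $(\epsilon,K)$-simple on $[N]$.
\begin{enumerate}
\item Let $N_0\le V\le2N/N_0$ and $M=2N/V$, and let $\alpha$ be $1$-bounded and supported in $[M]$. Then
$$\sum_{V<n\le2V}\Big|\sum_m\alpha(m)\xi(mn)\Big|\le N^{1+o(1)}\big(\epsilon^{1/2}+K_1^C\|\alpha\|_{U^s[M]}^c\big).$$
\item Let $W=a*1$, where $a$ is supported in $[N_0^2]$ and $|a|\le N^{o(1)}$. Then
$$\Big|\sum_nW(n)\xi(n)\Big|\le N^{1+o(1)}\Big(\epsilon^{1/2}+N^{-c}+K_1^C\max_{N^{1/2}\le M\le N}\|W1_{[M]}\|_{U^s[M]}^c\Big).$$
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{lem-periods} gives $\tilde g_j$ and $\nu_j$ for each factor. Let $\tilde\xi=\tilde g_1\cdots\tilde g_r$, so that $\sum|\xi-\tilde\xi|\ll\epsilon^{1/2}N$. By the divisor bound, replacing $\xi$ by $\tilde\xi$ changes each left side by at most $\epsilon^{1/2}N^{1+o(1)}$. So we prove both statements for $\tilde\xi$. Put $\epsilon'=\epsilon^{1/2}\log^2N$.

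(1) For each $n$, apply Lemma \ref{lem-remove} with $b_j(m)=\tilde g_j(mn)$ and the measures $\nu_j^{(n)}$. This gives
$$\Big|\sum_m\alpha(m)\tilde\xi(mn)\Big|\ll M\big([\alpha]_{\nu_1^{(n)},\dots,\nu_r^{(n)}}/M\big)^{1/2^r}+\epsilon'M.$$
Since $0\le\widehat{\nu_j^{(n)}}\le1$, Lemma \ref{lem-trans} verifies the hypothesis of Lemma \ref{lem-concat} for the family indexed by $n\in(V,2V]$, with $\Theta\ll K_1^4$. Averaging over $n$ and using H\"older's inequality, we obtain (1).

(2) We reduce to (1) by inserting small primes into the smooth variable. Let $t=2^{r+2}$ and $B=N_0^{1/t}$, and let $\cP$ be the set of primes in $(B,2B]$. For $1\le l\le N^{1/3}$ put $\Sigma(l)=l\sum_{n\ge1}\tilde\xi(ln)$.

By \eqref{eq-section}, the atoms of $\nu_j^{(l)}$ are at most $1/B$. We apply Lemmas \ref{lem-remove} and \ref{lem-primes} to the function $w$ of the interval $[2N/l]$, with $b_j(n)=\tilde g_j(ln)$. This gives
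$$\Sigma(l)=\E_{p\in\cP}\Sigma(lp)+O(\mathcal E),\qquad\mathcal E=N^{1+o(1)}\big(\epsilon'+B^{-1/2^r}\big).$$
Let $d\le N_0^2$. Since $d(2B)^t\le N^{1/3}$, we may iterate this $t$ times starting from $l=d$. We get $\Sigma(d)=\E\,\Sigma(dn)+O(\mathcal E)$, where $n=p_1\cdots p_t$ is a product of $t$ independent uniform elements of $\cP$. Multiplying by $a(d)/d$ and summing over $d$, we find that
$$\sum_{m\ge1}W(m)\tilde\xi(m)=\E\ n\sum_{m\ge1}W(m)\tilde\xi(mn)+O(N^{o(1)}\mathcal E).$$
The random number $n$ lies in $(N_0,2^tN_0]$, and it takes each value with probability at most $t!\,|\cP|^{-t}\le N^{o(1)}/n$. We split this range dyadically and apply (1), taking for $\alpha$ the function $W1_{[M]}$ divided by a factor $N^{o(1)}$. As $M\asymp N^{9/10}$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\epsilon=N^{-\kappa}$. The function $g_0(n)=1_{[N]}(n)\log n/\log N$ has total variation $2$, so $d_{g_0}(h,0)\le2|h|/N$. Hence it is $(\epsilon,O(1/\epsilon))$-simple. We shall apply Proposition \ref{prop-types} to $\xi$ and to $g_0\xi$, with $K_1\ll N^{2c}$.

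For an arithmetic function $f$, write $f_\le=f1_{[N_0]}$ and $f_>=f-f_\le$. Put
$$W_0=\mu_\le*\mu_\le*1,\quad W_1=\mu_\le*1,\quad W_2=(\mu1_{(R,N_0]}\log)*1,\quad W_3=\mu_\le*\Lambda_\le*1.$$
Vaughan's identities are \eqref{eq-vaughan} and $\Lambda=\Lambda_\le+\mu_\le*\log-W_3+\mu_>*\Lambda_>*1$. They give
\begin{align*}
\mu&=2\mu_\le-W_0+\mu_>*(\mu_>*1),\\
\Lambda-\Lambda^\sharp_R&=\Lambda_\le+W_1\log-W_2-W_3+\mu_>*(\Lambda_>*1).
\end{align*}
The first terms on the right are negligible.

In the last terms, the functions in parentheses are supported on $n>N_0$ and are bounded by $N^{o(1)}$ on $[N]$. We split $n$ dyadically and apply Proposition \ref{prop-types}(1) with $\alpha=\mu1_{(N_0,M]}$. By Proposition \ref{prop-gowers}, the Gowers norm of $\alpha$ is $O(N^{-c'})$ for some $c'=c'(r)>0$.

To the remaining terms we apply Proposition \ref{prop-types}(2). For the term $W_1\log$ we use $g_0\xi$ in place of $\xi$. Outside $[N_0]$ we have
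$$W_0=-\mu_>*(\mu_\le*1),\qquad W_1=-\mu_>*1,\qquad W_3=-\mu_>*(\Lambda_\le*1).$$
A function supported in $[N_0]$ and bounded by $N^{o(1)}$ has $U^s[M]$ norm at most $N^{o(1)}(N_0/M)^{1/2^s}$. So Corollary \ref{cor-conv} gives $\|W_i1_{[M]}\|_{U^s[M]}\ll N^{-c'}$ for $0\le i\le3$ and $N^{1/2}\le M\le N$, where now $c'=c'(r,\rho)$.

Altogether, the left side of \eqref{eq-main} is at most $N^{1+o(1)}(N^{-\kappa/2}+N^{2cC-c''})$, where $C$ and $c''>0$ depend only on $r$ and $\rho$. If $c$ is small enough, then $2cC-c''\le-c\le-\kappa$. This finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-pisot} and Corollary \ref{cor-pnt}}

We first cut the expansion of $n$ in a scale sequence into blocks. We then show that a function of a sparse family of blocks is simple.

\subsection{Blocks of digits}\label{sec-blocks}

Fix a scale sequence. Identify its ring $\cO$ with $\Z^D$ by means of a basis. The archimedean embeddings of $\cO$ give a splitting $\R^D=\R\mathbf e\oplus E$ in which each $z\in\cO$ is written as $z\mathbf e+z^*$. The coefficient of $\mathbf e$ is the real number $z$, and $z^*\in E$ collects the other conjugates. Let $\pr:\R^D\to\R$ be the coefficient of $\mathbf e$. If $D=1$, then $z^*=0$. In the Pisot case, $|(\lambda^j)^*|$ decays exponentially in $j$.

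Let $0<\eta<1/10$ be fixed, $Y=N^\eta$ and $m=\lfloor1/\eta\rfloor$. Implied constants may depend on $\eta$. Let $k_i$ be the least $k$ with $H_k\ge Y^i$. Put $Y_i=H_{k_i}\asymp Y^i$ and $\lambda_i=Y_{i+1}/Y_i\in\cO$. There is $\theta\in(0,1/2]$, depending only on the scale sequence, such that
\begin{equation}\label{eq-conj}
|z^*|\ll Y^{-2\theta}\quad\text{whenever }z=\sum_{k\ge k_{i+1}}a_kH_k/Y_i\text{ is a finite sum with bounded }a_k\in\Z.
\end{equation}

Given $\gamma>0$, $n_*\in\Z$ and offsets $\vartheta_i\in[0,1)^D$, define for $1\le i\le m$
$$u_i(n)=\frac{n+n_*}{\gamma Y_i}\,\mathbf e+\vartheta_i,\qquad Z_i(n)=\lfloor u_i(n)\rfloor\in\Z^D=\cO.$$
The integer part is taken in each coordinate. The \emph{blocks of digits} of $n$ are
$$\fd_i(n)=Z_i(n)-\lambda_iZ_{i+1}(n)\quad(1\le i<m),\qquad\fd_m(n)=Z_m(n).$$
Call $n\in[N]$ \emph{exceptional} if some coordinate of some $u_i(n)$ is within $Y^{-\theta}$ of an integer. We require the offsets to be such that only $O(NY^{-\theta})$ numbers are exceptional. Such offsets exist, since this is the expected number for random ones.

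\begin{lem}\label{lem-blocks}
Let $J\subseteq[m]$ be contained in $d$ residue classes modulo $100d$. Let $g$ be $1$-bounded and supported in $[N]$, and suppose that on $[N]$ it is a function of $(\fd_i(n))_{i\in J}$. Then $g$ is $\big(O(Y^{-\theta}),O(Y^{4d+6})\big)$-simple. If $\cO=\Z$ and $\gamma=1$, then $g$ may depend on $n\bmod Y_1$ as well.
\end{lem}

\begin{proof}
Call $j$ \emph{free} if $3\le j\le m-2$ and $J\cap[j-2,j+1]=\emptyset$. We claim that $S(g,O(Y^{-\theta});Y^j,Y^{j+1})=1$ when $j$ is free.

Let $|h|\le Y^{j+1}$. The greedy algorithm gives $t=\sum_{k\ge k_{j-1}}a_kH_k$, with bounded $a_k\in\Z$, such that $h/\gamma=t+O(Y^{j-1})$. Let $h_0$ be an integer nearest to $\gamma t$. Then $|h-h_0|\le Y^j$ and $h_0\ll Y^{j+1}\le N/Y$.

For $1\le i\le j-2$, the number $z_i=t/Y_i$ lies in $\cO$. By \eqref{eq-conj},
$$u_i(n+h_0)-u_i(n)=z_i\mathbf e+O(1/Y)=z_i+O(Y^{-2\theta}),$$
where the last $z_i$ is read as a vector in $\Z^D$. For $i\ge j+2$ the same difference is $O(1/Y)$. So if $n$ is not exceptional, the shift by $h_0$ adds $z_i$ to $Z_i(n)$ in the first range and leaves $Z_i(n)$ unchanged in the second. Since $z_i=\lambda_iz_{i+1}$ for $i\le j-3$, it preserves $\fd_i(n)$ for all $i\in J$. If $\cO=\Z$ and $\gamma=1$, then $h_0=t$ is also a multiple of $Y_1$. Hence $d_g(h,h-h_0)=d_g(h_0,0)\ll Y^{-\theta}$, and the claim is proved.

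For every $j$ we have the trivial bound $S(g,\epsilon;Y^j,Y^{j+1})\ll Y$. Translation invariance of $d_g$ gives
$$S(g,\epsilon_1+\epsilon_2;L,L'')\le S(g,\epsilon_1;L,L')\,S(g,\epsilon_2;L',L'').$$
If $1\le L\le L'\le N$, then $[L,L']$ is covered by $s\le2+\log_Y(L'/L)$ consecutive intervals $[Y^j,Y^{j+1}]$ with $0\le j\le m$. At most $s/25+4d+5$ of these $j$ are not free. Therefore $S(g,O(Y^{-\theta});L,L')\ll Y^{4d+6}(L'/L)^{1/25}$.
\end{proof}

\subsection{Factoring the orbits of a Pisot system}

Let $(X,T)$ be as in Definition \ref{def-pisot}. We may assume that $f(x)=f(x_{-\ell}\cdots x_\ell)$, where $f$ is defined on all words of length $2\ell+1$ and $|f|\le1$. Note that the lengths $|\sigma_k(a)|$ are bounded and that $|w_k(a)|\asymp H_k$.

\begin{prop}\label{prop-factor}
For $x\in X$ there is a sum $\xi$ of $(\log N)^{O(1)}$ functions such that
$$\sum_{n\le N}|f(T^nx)-\xi(n)|\ll N/Y,$$
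and each of these functions is a product of $101$ functions which are $\big(O(Y^{-\theta}),O(Y^{2D+10})\big)$-simple on $[N]$. The implied constants do not depend on $x$.
\end{prop}

\begin{proof}
{\bf Step 1: Tiles.} Let $k=k_{m+2}$, so that $k\ll\log N$ and $H_k\ge YN$. The word $x_{1-\ell}\cdots x_{N+\ell}$ occurs in some $w=w_k(b)w_k(b')$. Say that $x_n$ is at position $n+n_*$ of $w$, where positions are counted from $0$. We use the blocks of digits defined by this $n_*$ and by the $\gamma$ of Definition \ref{def-pisot}.

For each $j\le k$, the word $w$ is cut into \emph{tiles of level $j$}. A tile of type $a$ carries the word $w_j(a)$, and tiles of different levels are nested. For a tile $\tau$ of level $j$, let $s(\tau)$ be its first position. Let $z(\tau)\in\cO$ be the sum of $v(a)$ over the types $a$ of the tiles of level $j$ to the left of $\tau$. Put
$$\phi(\tau)=s(\tau)-\gamma H_jz(\tau).$$
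The part of $w$ to the left of $\tau$ consists of $O(1)$ tiles of each level between $j$ and $k$. Hence
$$z(\tau)^*\ll1,\qquad\phi(\tau)\ll(\log N)^{A+1}.$$
Since $v>0$, a tile is determined by its level and by $z(\tau)$. If $\tau$ has level $k_i$ and contains the position $n+n_*$, then $(n+n_*)/(\gamma Y_i)-z(\tau)=O(1)$. Together with $z(\tau)^*\ll1$, this shows that $z(\tau)-Z_i(n)$ lies in a bounded set $\mathcal F\subseteq\Z^D$.

\medskip\noindent{\bf Step 2: Labels.}
A \emph{label} is a sequence $(a_i,\zeta_i,t_i)_{i\le m}$ with $a_i\in\mathcal A$, $\zeta_i\in\mathcal F$ and $t_i\in\frac1{10m}\Z$, where $t_i\ll(\log N)^{A+1}$ with a large enough constant. There are $(\log N)^{O(1)}$ labels. For each label we define indicator functions $\chi_1,\dots,\chi_m$ on $[N]$.

Let $\chi_m(n)=1$ if some tile $\tau$ of level $k_m$ and type $a_m$ satisfies
$$z(\tau)=\fd_m(n)+\zeta_m,\qquad0\le\phi(\tau)-t_m<\tfrac1{10m}.$$
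For $i<m$, let $\chi_i(n)=1$ if a tile $\tau'$ of level $k_{i+1}$ and type $a_{i+1}$ contains a tile $\tau$ of level $k_i$ and type $a_i$ with
$$z(\tau)-\lambda_iz(\tau')=\fd_i(n)+\zeta_i-\lambda_i\zeta_{i+1},\qquad0\le\phi(\tau)-\phi(\tau')-t_i<\tfrac1{10m}.$$
The differences $z(\tau)-\lambda_iz(\tau')$ and $\phi(\tau)-\phi(\tau')$ depend only on the type of $\tau'$ and on the place of $\tau$ inside it. So this condition does not depend on the choice of $\tau'$. Each $\chi_i$ is a function of $\fd_i(n)$ alone.

Fix $n$. If $\chi_1(n)\cdots\chi_m(n)=1$, then the label determines nested tiles $\tau_m\supseteq\dots\supseteq\tau_1$ of types $a_i$, with
$$z(\tau_i)=Z_i(n)+\zeta_i,\qquad0\le\phi(\tau_1)-\sum_it_i<\tfrac1{10}.$$
Conversely, $n$ and $\tau_1$ determine the label. By Step 1, the tile of level $k_1$ containing $n+n_*$ does arise from a label.

\medskip\noindent{\bf Step 3: The position in the smallest tile.}
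When $\chi_1(n)\cdots\chi_m(n)=1$, the integer $n+n_*-s(\tau_1)$ is within $1/10$ of
$$y(n)=\gamma Y_1\pr\big(\{u_1(n)\}-\vartheta_1-\zeta_1\big)-\sum_it_i,$$
where $\{\cdot\}$ is the fractional part in each coordinate.

For an integer $j$ with $\ell\le j<|w_{k_1}(a_1)|-\ell$, let $F(j)$ be the value of $f$ on the subword of $w_{k_1}(a_1)$ centred at position $j$. Put $F(j)=0$ for all other integers $j$. Extend $F$ to $\R$ so that it is constant on each $[j-\frac14,j+\frac14]$ and linear in between. Let $\chi_0(n)=1_{[N]}(n)F(y(n))$, and let $\xi$ be the sum of $\chi_0\chi_1\cdots\chi_m$ over all labels.

Only the label whose tile $\tau_1$ contains $n+n_*$ can contribute to $\xi(n)$. So $|\xi|\le1$, and $\xi(n)=f(T^nx)$ unless $n+n_*$ is within $\ell$ of an end of that tile. This excludes $O(N/Y)$ values of $n$.

\medskip\noindent{\bf Step 4: Simplicity.}
Group $\chi_1,\dots,\chi_m$ according to the residue of the index modulo $100$. By Lemma \ref{lem-blocks} with $d=1$, each of the $100$ products is $(O(Y^{-\theta}),O(Y^{10}))$-simple.

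It remains to treat $\chi_0$. Split the integers $|h|\le N$ into $O(Y^{2D+1})$ classes. We put $h$ and $h'$ in one class when they lie in the same interval of length $N/Y$, and the points $h\mathbf e/(\gamma Y_1)$ and $h'\mathbf e/(\gamma Y_1)$ lie in the same cube of side $Y^{-2}$ in $\R^D/\Z^D$. In that case $y(n+h-h')=y(n)+O(1/Y)$ for every $n$ which is not exceptional. Since $F$ has Lipschitz constant at most $4$, we get $d_{\chi_0}(h,h')\ll Y^{-\theta}$. So $\chi_0$ is $(O(Y^{-\theta}),O(Y^{2D+1}))$-simple.
\end{proof}

\subsection{Sums over multiples of small numbers}

Let $R=N^{1/10}$. Since $1_{d\mid n}=d^{-1}\sum_{q\mid d}c_q(n)$, we have
$$\Lambda^\sharp_R=\sum_{q\le R}g_N(q)c_q,\qquad g_N(q)=-\sum_{d\le R,\ q\mid d}\frac{\mu(d)\log d}d.$$
The restriction of $\mu$ to the integers coprime to $q$ is $\mu*1_{\mathcal D}$, where $\mathcal D$ is the set of integers composed of primes dividing $q$. So
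$$g_N(q)=-\frac{\mu(q)}q\sum_{l\in\mathcal D}\frac1l\sum_{j\le R/(ql)}\frac{\mu(j)(\log j+\log ql)}j.$$
The series $\sum\mu(j)/j$ and $\sum\mu(j)\log j/j$ converge to $0$ and $-1$. It follows that $g_N(q)\ll q^{-1+o(1)}$ uniformly in $N$, and that $g_N(q)\to\mu(q)/\varphi(q)$ as $N\to\infty$.

\begin{lem}\label{lem-tail}
For $1\le Q\le R$ and $x\in X$,
$$\sum_{Q<q\le2Q}g_N(q)\sum_{n\le N}c_q(n)f(T^nx)\ll NQ^{-1/2+o(1)}+Q^4.$$
\end{lem}

\begin{proof}
The function $\sum_{Q<q\le2Q}g_N(q)c_q$ is $O(Q^{1+o(1)})$. Cut $[N]$ into tiles of a level at which the lengths are $\asymp Q^2$. We discard the two incomplete tiles and the positions within $\ell$ of an end of a tile. This costs $O\big((Q^2+N/Q^2)Q^{1+o(1)}\big)$.

Divide the tiles into $O(N/Q^3+1)$ groups, each consisting of at most $Q$ tiles of one type inside an interval of length $O(Q^3)$. Consider one group, and let $\mathcal S$ be the set of its starting points. On this group $f(T^{s+h}x)=u(h)$ for $s\in\mathcal S$, where $u$ is $1$-bounded and supported in an interval of length $O(Q^2)$. The contribution of the group is therefore
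$$\ll Q^{-1+o(1)}\sum_{Q<q\le2Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}|\widehat u(a/q)|\,|\widehat{1_{\mathcal S}}(a/q)|.$$
By the large sieve, $\sum_{q,a}|\widehat u(a/q)|^2\ll Q^4$. By the divisor bound,
$$\sum_{q,a}|\widehat{1_{\mathcal S}}(a/q)|^2\le\sum_{Q<q\le2Q}q\cdot\#\{(s,s')\in\mathcal S^2:\ q\mid s-s'\}\ll Q^{3+o(1)}.$$
So by Cauchy--Schwarz each group contributes $O(Q^{5/2+o(1)})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pisot}]
Let $c=c(101,1/10)$ be given by Theorem \ref{main}. Choose $\eta$ with $(2D+11)\eta<c$, and put $\kappa=\theta\eta/2$. The factors in Proposition \ref{prop-factor} are then $(N^{-\kappa},N^c)$-simple. By Theorem \ref{main}, the sums of $f(T^nx)$ against $\mu$ and against $\Lambda-\Lambda^\sharp_R$ over $n\le N$ are $O(N^{1-\kappa/4})$, uniformly in $x$. Applying Lemma \ref{lem-tail} to $Q,2Q,4Q,\dots$, we see that the terms of $\Lambda_R^\sharp$ with $q>Q$ contribute $O(NQ^{-1/3}+N^{2/5})$. This finishes the proof.
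\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-pnt}]
We use Robinson's theorem \cite{Rob}. If $(X,T)$ is uniquely ergodic and $|z|=1$, then $N^{-1}\sum_{n\le N}z^nf(T^nx)$ converges uniformly in $x$ in each of two cases. The first is that $z$ is not an eigenvalue, and then the limit is $0$. The second is that $z$ has a continuous eigenfunction.

Let $f$ be locally constant. In case (1), the average $N^{-1}\sum_{n\le N}c_q(n)f(T^nx)$ tends uniformly to $\int f\,dm$ for $q=1$ and to $0$ for $q>1$. In case (2), the system is uniquely ergodic and every eigenvalue has a continuous eigenfunction, by Host's theorem \cite{Host}. So these averages again converge uniformly.

We let $N\to\infty$ and then $Q\to\infty$ in Theorem \ref{thm-pisot}. It follows that $N^{-1}\sum_{n\le N}\Lambda(n)f(T^nx)$ converges uniformly, with limit $\int f\,dm$ in case (1). Since $\sum_{n\le N}\Lambda(n)\sim N$, this extends to all $f\in C(X)$ by uniform approximation. Partial summation then gives the stated averages over primes.
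\end{proof}

\section{Proof of Theorem \ref{thm-digits}}

We use Subsection \ref{sec-blocks} with $H_k=q^k$, $\gamma=1$, $n_*=0$ and all offsets equal to zero. These offsets are allowed. Indeed $Y\le Y_i\ll N$, so the number of $n\le N$ with $\|n/Y_i\|\le Y^{-\theta}$ is at most
$$(N/Y_i+1)(2Y^{-\theta}Y_i+1)\ll NY^{-\theta}.$$
Now $\fd_i(n)$ is the integer formed by the digits of $n$ in the positions $k_i\le j<k_{i+1}$, or $j\ge k_m$ when $i=m$. The remaining digits are determined by $n\bmod Y_1$.

(1) Each monomial of $P$ involves at most $d$ of the blocks $\fd_i$. Assign to it a set of $d$ residue classes modulo $100d$ which contains their indices, and collect the monomials with the same set. This writes $\xi1_{[N]}$ as a product of $r\le(100d)^d$ functions, and Lemma \ref{lem-blocks} applies to each of them. The number $r$ does not depend on $\eta$. So we may choose $\eta$ with $(4d+7)\eta<c(r,\rho)$ and apply Theorem \ref{main} with $\kappa=\theta\eta/2$.

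(2) Fix the state of the program at each of the $m$ boundaries between blocks, and also its final state. This writes $\xi1_{[N]}$ as a sum of at most $W^{m+1}$ terms. Each term is a $1$-bounded function of $n\bmod Y_1$ multiplied by one indicator function of $\fd_i(n)$ for each $i$. Grouping the indices modulo $100$, we obtain a product of $100$ functions to which Lemma \ref{lem-blocks} applies with $d=1$. Choose $\eta$ with $11\eta<c(100,\rho)$, and put $\kappa=\theta\eta/2$. Theorem \ref{main} gives the bound $O(W^{m+1}N^{1-\kappa/3})$. This is $O(N^{1-\kappa/6})$ when $W\le N^{\kappa/(6m+6)}$, and the proof is complete. \qed

\end{document}
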